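# Spillover Effects Without Low Rank: Optimal Rates by Singular Value Thresholding

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study estimation of the average indirect (spillover) effect of a treatment from one randomized experiment on a network. Li and Wager (2022) obtained an error of order $\sqrt{\rho_n}$ for networks of density $\rho_n$ drawn from a graphon of known finite rank, and left the optimal rate open. We show that the optimal rate is $\sqrt{\rho_n}$ for every bounded graphon whose degree function is bounded away from zero, down to logarithmic degrees. The upper bound comes from subtracting a hard-thresholded surrogate from the adjacency matrix. It requires no rank, smoothness or spectral-gap condition on the graphon. The lower bound holds for every experimental design. We also prove a central limit theorem and construct confidence intervals of optimal order. Finally, we determine, up to constants, the minimax risk of a Bernoulli experiment on each fixed network with balanced degrees. On a vertex-transitive network of degree $d$ it is $1\wedge nd^2/\mathcal E^2$, where $\mathcal E$ is the sum of the singular values of the adjacency matrix.

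## 1 Introduction

Many experiments are run on units that interact. A vaccine protects the contacts of those who receive it, and a subsidy changes the behavior of the recipients' neighbors. The average indirect effect measures this spillover (Hudgens and Halloran, 2008; Hu, Li and Wager, 2022). It is hard to estimate when units have many neighbors. Under independent randomization, almost every unit sees almost the same fraction of treated neighbors, and the natural unbiased estimator has a variance of order $n\rho_n^2$ on a network with $n$ nodes and density $\rho_n$. This variance can diverge.

Li and Wager (2022) showed that random graph models offer a way out. They assume that the network is sampled from a graphon of finite rank $r$, and they balance the unbiased estimator along the top $r$ eigenvectors of the adjacency matrix. If $r$ is known and $n^{-1/2+\epsilon}\le\rho_n\le n^{-\epsilon}$, the resulting estimator is asymptotically normal at rate $\sqrt{\rho_n}$.

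Their work leaves open whether this rate is optimal. It also says nothing about graphons of infinite rank, which include most latent position models. The proof relies on estimating the eigenfunctions of the graphon, and this is not possible for eigenvalues below the noise level.

We resolve both issues with an idea from Klopp and Noskov (2025), who study interventions in graphon games. They observe that a downstream quantity controlled by the operator norm does not require accurate eigenvectors. Hard thresholding of the adjacency matrix $\mathbf A$ at the noise level $\lambda$ gives a surrogate $\widehat{\mathbf A}_\lambda$ that is close in operator norm for every graphon, and Weyl's inequality bounds its complexity. They compute with the surrogate. We discard it and weight the outcomes by the residual $\mathbf A-\widehat{\mathbf A}_\lambda$. The two properties of thresholding then control the two parts of the error:

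- **(P1)** The residual has small operator norm. This bounds the variance.
- **(P2)** The surrogate holds a small share of the Frobenius norm of $\mathbf A$. This bounds the bias.

For every bounded graphon, the residual has norm $O(\sqrt{n\rho_n})$ and the share is $O(\rho_n)$. Together they give a mean squared error of order $\rho_n$. We prove that no estimator improves on this order, under any design. The same analysis extends to fixed networks, where it gives the order of the minimax risk network by network.

Our estimator is a modification of that of Li and Wager, who also suggest choosing the rank in practice by the thresholding rule of Chatterjee (2015). Lu, Li and Liu (2024) develop a design-based theory of eigenvector adjustment for outcomes that are additive in the treatments. Fan, Leng and Wu (2025) study regression adjustment in the graphon model and retain low rank for variance estimation. Park and Wager (2026) consider convergent sequences of networks. Lower bounds are known for the parametric linear-in-means model (Hayes and Levin, 2024) and for total and direct effects in exposure models (Karwa and Airoldi, 2026). To our knowledge, none of these works gives the optimal rate for the indirect effect in the model below.

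Section 2 introduces the model. Section 3 bounds the error of a general weighted estimator. Section 4 studies the thresholded estimator and contains our results for graphons. Section 5 treats fixed networks. All proofs are in the appendix.

#### Notation

Matrices are written in bold. We write $\|\cdot\|$ for the Euclidean norm, and $\|\cdot\|_{\rm op}$ and $\|\cdot\|_F$ for the operator and Frobenius norms. The matrix $\mathbf K^\circ$ is $\mathbf K$ with its diagonal set to zero. We also use the norm
$$N(\mathbf K)=\max_{y\in[-1,1]^n}\|\mathbf K^\top y\|,\qquad\text{which satisfies}\quad \|\mathbf K\|_F\le N(\mathbf K)\le\sqrt n\,\|\mathbf K\|_{\rm op}.\tag{1}$$
The first inequality follows by averaging over random signs $y$. The letters $c,C$ denote positive absolute constants that may change from line to line.

## 2 Preliminaries

#### Experiments on a network

Let $\mathbf A$ be the adjacency matrix of a simple graph on $n$ nodes with degrees $d_i\ge1$. Set $\mathbf D=\operatorname{diag}(d_i)$ and $\mathbf P=\mathbf D^{-1}\mathbf A$. We measure the imbalance of the degrees by
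$$\Lambda=\max_j\sum_i\mathbf P_{ij},\qquad 1\le\Lambda\le d_{\max}/d_{\min}.$$

In a Bernoulli experiment, the treatments $Z_1,\dots,Z_n\in\{0,1\}$ are independent with mean $p\in(0,1)$. Put $z_i=Z_i-p$ and $v=p(1-p)$. As in Li and Wager (2022), an outcome depends on the unit's own treatment and on its fraction of treated neighbors:
$$Y_i=f_i\big(Z_i,(\mathbf PZ)_i\big).$$
The functions $f_i:\{0,1\}\times[0,1]\to[-1,1]$ are unknown and may all be different. Let $\mathcal F$ be the class of collections $f=(f_i)$ that are $1$-Lipschitz in the second argument. Let $\mathcal F_k\subset\mathcal F$ be the subclass in which the first $k$ derivatives in that argument are bounded by $1$.

For a function $F$ of $Z$, let $\partial_jF$ be its value with $Z_j=1$ minus its value with $Z_j=0$. The **average indirect effect** is
$$\tau=\frac1n\sum_i\tau_i,\qquad \tau_i=\sum_{j\ne i}\mathbb E\,\partial_jY_i .$$
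Unless we say otherwise, expectations are over $Z$ only.

#### Graphons as random network models

Let $W:[0,1]^2\to[0,1]$ be symmetric and measurable, and let $\rho_n\in(0,1]$. Draw independent uniform variables $\xi_1,\dots,\xi_n$. Set $\mathbf Q_{ij}=\rho_nW(\xi_i,\xi_j)$ for $i\ne j$ and $\mathbf Q_{ii}=0$, and include each edge $ij$ independently with probability $\mathbf Q_{ij}$. For some $\kappa\in(0,1]$ and a sufficiently large absolute constant $C$, we assume
$$\inf_x\int_0^1W(x,y)\,dy\ge\kappa,\qquad \kappa\,n\rho_n\ge C\log n.\tag{2}$$

#### Estimation problem

An estimator is a function of $(\mathbf A,Z,Y)$. For a class $\mathcal G$ of outcome functions, define
$$R(\mathbf A,\mathcal G)=\inf_{\hat\tau}\sup_{f\in\mathcal G}\mathbb E(\hat\tau-\tau)^2 .$$
Let $R^*(\mathbf A,\mathcal G)\le R(\mathbf A,\mathcal G)$ be the same quantity when the experimenter may also choose any distribution of $Z$ on $\{0,1\}^n$. The target $\tau$ remains the one defined above. We prove upper bounds over $\mathcal F$ and lower bounds over $\mathcal F_3$, the smoothness class of Li and Wager.

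## 3 Weighted Estimators of the Indirect Effect

To a matrix $\mathbf K\in\mathbb R^{n\times n}$ we associate the estimator and the bias index
$$\hat\tau_{\mathbf K}=\frac{Y^\top\mathbf K^\circ z}{nv},\qquad b(\mathbf K)=\frac1n\sum_i\big|1-(\mathbf K\mathbf P^\top)_{ii}\big| .$$
The usual unbiased estimator corresponds to $\mathbf K=\mathbf A$. The next theorem shows how far we may move away from this choice.

**Theorem 1.** *For every network, every $\mathbf K$ and every $f\in\mathcal F$,*
$$|\mathbb E\hat\tau_{\mathbf K}-\tau|\le b(\mathbf K),\qquad \operatorname{Var}\hat\tau_{\mathbf K}\le\frac{144\,\Lambda\,N(\mathbf K)^2}{v\,n^2}.$$

The proof is given in Appendix A.

*Remark 1 (Why the operator norm appears).* The bias depends on $\mathbf K$ only through $n$ linear functionals, even though the outcomes are nonlinear. Subject to keeping these close to one, we are free to shrink $\mathbf K$. By (1), the variance is at most of order $\|\mathbf K\|_{\rm op}^2/n$. The unbiased estimator is poor because $\|\mathbf A\|_{\rm op}$ is of order $n\rho_n$.

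## 4 Estimation by singular value thresholding

### 4.1 The residual estimator

Let $\mathbf A=\sum_k\mu_ku_ku_k^\top$ be a spectral decomposition. For $\lambda>0$, define
$$\widehat{\mathbf A}_\lambda=\sum_{k:\,|\mu_k|\ge\lambda}\mu_ku_ku_k^\top,\qquad \mathbf K_\lambda=\mathbf A-\widehat{\mathbf A}_\lambda,\qquad\hat\tau_\lambda=\hat\tau_{\mathbf K_\lambda}.$$
The share of row $i$ held by the surrogate, and its average, are
$$\nu_i=\frac{\|\widehat{\mathbf A}_\lambda e_i\|^2}{d_i},\qquad\nu(\lambda)=\frac1n\sum_i\nu_i .$$

**Theorem 2.** *For every network and every $\lambda>0$,*
$$\sup_{f\in\mathcal F}\mathbb E(\hat\tau_\lambda-\tau)^2\le\nu(\lambda)^2+\frac{144\,\Lambda\lambda^2}{vn}.$$
*Moreover, if a matrix $\mathbf Q$ satisfies $\|\mathbf A-\mathbf Q\|_{\rm op}\le\lambda/2$, then $\nu(\lambda)\le4\|\mathbf Q\|_F^2/(nd_{\min})$.*

The proof is given in Appendix B. The first bound can be computed from the network before the experiment is run.

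*Remark 2.* The estimator $\hat\tau_\lambda$ differs from the principal component balancing estimator of Li and Wager in two ways. A threshold replaces the known rank, and the diagonal of the weights is deleted. Without the deletion, direct effects would leak into the estimate through the diagonal of $\widehat{\mathbf A}_\lambda$, which is harder to control when the rank grows.

### 4.2 Optimal rate for arbitrary graphons

In the rest of this section we fix $\lambda=20\sqrt{d_{\max}}$. This choice uses no knowledge of $W$, $\kappa$ or $\rho_n$.

**Theorem 3.** *Assume (2). With probability at least $1-2n^{-2}$ over the network,*
$$\sup_{f\in\mathcal F}\mathbb E(\hat\tau_\lambda-\tau)^2\le\frac{C\rho_n}{\kappa^2v}.$$

The proof is given in Appendix C. The supremum is taken after the network is drawn, so the outcome functions may depend on the network in any way.

For lower bounds we use the following lemma. It asks that the variation in exposure created by the design can be imitated by random baseline outcomes.

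**Lemma 1.** *Fix a network and a design. Let $\theta\in[0,1]^n$ have average $\bar\theta$. Suppose that $\operatorname{diag}(\theta)\mathbf P=\mathbf H\mathbf L$, where every row of $\mathbf H$ has norm at most $1$ and $\mathbb E\|\mathbf Lz\|^2\le1$ under the design. Then every estimator satisfies*
$$\sup_{f\in\mathcal F_3}\mathbb E(\hat\tau-\tau)^2\ge c\,\bar\theta^{\,2}.$$

**Theorem 4.** *Assume (2). With probability at least $1-2n^{-2}$ over the network,*
$$R^*(\mathbf A,\mathcal F_3)\ge c\,\kappa^2\rho_n .$$

Both results are proved in Appendix D. Theorems 3 and 4 show that the optimal rate is $\sqrt{\rho_n}$ for each individual graphon. In particular, for fixed $\kappa$ and $p$, uniformly consistent estimation is possible if and only if $\rho_n\to0$. Clustered designs cannot improve the rate. A design can create large differences in exposure only through the signal $\mathbf Q$, and such differences are confounded with the baselines.

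*Remark 3 (Population estimand).* Li and Wager also take the $f_i$ to be i.i.d. and consider $\tau_\infty=\mathbb E\beta_i$, where $\beta_i=pf_i'(1,p)+(1-p)f_i'(0,p)$. We have $\tau_i=\mathbb Ef_i'(Z_i,(M+V)/d_i)$, with $M$ binomial$(d_i-1,p)$ and $V$ uniform on $[0,1]$. On $\mathcal F_3$, a Taylor expansion therefore gives $|\tau_i-\beta_i|\le1/d_i$. Hence $\hat\tau_\lambda-\tau_\infty=O_{\mathbb P}(\sqrt{\rho_n})$ whenever $\rho_n\ge n^{-2/3}$, a range that contains theirs. This rate is optimal for Bernoulli experiments in their model as well. Indeed, take $\mathbf H=\mathbf I$ and a constant $\theta$ of order $\sqrt{\rho_n}$ in the proof of Lemma 1. The two hypotheses then have i.i.d. $f_i$, and their values of $\tau_\infty$ differ by order $\sqrt{\rho_n}$.

### 4.3 Confidence intervals

Write $f_i(Z_i,p)=a_i+\delta_iz_i$ and $\mathbf K=\mathbf K_\lambda^\circ$. Define
$$s_n^2=\frac{\|\mathbf Ka\|^2}{n^2v}+\frac1{n^2}\sum_{i<j}(\delta_i+\delta_j)^2\mathbf K_{ij}^2,\qquad \hat s_n^2=\frac{2\|\mathbf KY\|^2}{n^2v}.$$

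**Theorem 5.** *Fix $W$ and $p$, and assume (2). Suppose that $\rho_n\le n^{-\gamma}$ for some $\gamma>0$, that $f\in\mathcal F_2$ for each $n$, and that $\mathbb P(s_n^2\ge c_0\rho_n)\to1$ for some $c_0>0$. Then*
$$\frac{\hat\tau_\lambda-\tau}{s_n}\Rightarrow\mathcal N(0,1),\qquad \hat s_n^2\ge(1-o_{\mathbb P}(1))\,s_n^2,\qquad \hat s_n^2=O_{\mathbb P}(\rho_n).$$

The proof is given in Appendix E. It follows that the normal interval based on $\hat s_n$ has at least its nominal coverage asymptotically, and its length is $O_{\mathbb P}(\sqrt{\rho_n})$.

## 5 Back to Fixed Networks

Theorem 1 suggests optimizing the weights. Define
$$r(\mathbf A)=\min_{\mathbf K}\Big\{b(\mathbf K)+\frac{N(\mathbf K)}n\Big\}.$$
The next theorem shows that, up to constants, no estimator does better than the minimizer.

**Theorem 6.** *For every network,*
$$c\,r(\mathbf A)^2\le R(\mathbf A,\mathcal F_3)\le R(\mathbf A,\mathcal F)\le\frac{144\,\Lambda}{v}\,r(\mathbf A)^2 .$$

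The proof is given in Appendix F. It follows the duality between linear estimators and hardest subproblems introduced by Donoho (1994).

The rate is explicit in two settings. The first involves the *energy* $\mathcal E=\sum_k|\mu_k|$ of the network (Gutman, 1978). In both corollaries, $R(\mathbf A)$ denotes the risk over either $\mathcal F$ or $\mathcal F_3$.

**Corollary 1.** *If the network is vertex-transitive of degree $d$, then, with constants depending only on $p$,*
$$R(\mathbf A)\asymp1\wedge\frac{nd^2}{\mathcal E^2}.$$

**Corollary 2.** *Suppose that edges appear independently with probabilities $\mathbf Q_{ij}\le1/2$, that all expected degrees lie in $[\kappa d,d]$, and that $\kappa d\ge C\log n$. Then $R(\mathbf A)\asymp d/n$ with probability at least $1-n^{-2}$, with constants depending only on $\kappa$ and $p$.*

The proofs are given in Appendix G. Three examples show that the degree alone does not determine the rate.

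| Network | Order of the minimax risk |
|---|---|
| Disjoint cliques of size $d+1$ | $1\wedge d^2/n$ |
| Ring, each node joined to its $d$ nearest nodes ($d$ even, $n\ge3d$) | $1\wedge d^2/(n\log^2d)$ |
| The same ring with each edge kept with probability $1/2$ ($d\ge C\log n$) | $d/n$ |

The last two networks have the same large-scale geometry. The randomness of the edges in the last one is what makes the spillover easier to estimate.

## 6 Conclusion

We showed that $\sqrt{\rho_n}$ is the optimal rate for the indirect effect on networks sampled from a graphon, and that low rank plays no role in it. Thresholding at the noise level attains this rate under Bernoulli randomization, and no other design improves it. For fixed networks with balanced degrees we characterized the minimax risk up to constants. We did not determine sharp constants. We also assumed a bounded graphon, whereas Li and Wager allow finite-rank graphons with unbounded, light-tailed eigenfunctions. For networks with hubs, the bounds in Theorem 6 differ by the factor $\Lambda$.

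## Appendix A. Proof of Theorem 1

**Step 1. Bias.** For any function $F$ of $Z$ we have $\mathbb E[z_jF]=v\,\mathbb E\partial_jF$. Let $j\ne i$. Then $\partial_jY_i=0$ unless $j$ is a neighbor of $i$, and the neighbors of $i$ play symmetric roles. Hence $\mathbb E\partial_jY_i=\mathbf P_{ij}\tau_i$. Since $\mathbf P_{ii}=0$, we obtain
$$\mathbb E\hat\tau_{\mathbf K}=\frac1n\sum_i\tau_i(\mathbf K\mathbf P^\top)_{ii}.$$
The Lipschitz condition gives $|\partial_jY_i|\le\mathbf P_{ij}$ for $j\ne i$. Thus $|\tau_i|\le1$, and the bias bound follows.

**Step 2. Variance.** For functions $G,H$ of $Z$, checking the cases $Z_j=0$ and $Z_j=1$ gives
$$\partial_j(GH)=G\,\partial_jH+H\,\partial_jG+(1-2Z_j)\,\partial_jG\,\partial_jH .$$
Let $\mathbf M=\mathbf K^\circ$, $F=Y^\top\mathbf Mz$ and $\mathbf J_{ij}=\partial_jY_i$. Then
$$\partial_jF=(\mathbf M^\top Y)_j+(\mathbf J^\top\mathbf Mz)_j+(1-2Z_j)\sum_i\mathbf J_{ij}\mathbf M_{ij}.\tag{3}$$
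The rows of $\mathbf P$ sum to $1$ and its columns sum to at most $\Lambda$, so $\|\mathbf P\|_{\rm op}\le\sqrt\Lambda$ by the Schur test. Since $|\mathbf J_{ij}|\le(2\mathbf I+\mathbf P)_{ij}$, we get $\|\mathbf J\|_{\rm op}\le3\sqrt\Lambda$.

Regard the three terms in (3) as vectors indexed by $j$. Their norms are at most $N(\mathbf M)$, $3\sqrt\Lambda\|\mathbf Mz\|$ and $3\sqrt\Lambda\|\mathbf M\|_F$. The last bound uses the Cauchy–Schwarz inequality in each column. We have $\mathbb E\|\mathbf Mz\|^2=v\|\mathbf M\|_F^2$ and $v\le1/4$. By (1) and Proposition 1,
$$\operatorname{Var}F\le v\big(1+\tfrac32+3\big)^2\Lambda N(\mathbf M)^2\le36\,v\Lambda N(\mathbf M)^2 .$$
Finally, $N(\mathbf M)\le N(\mathbf K)+\|\mathbf K\|_F\le2N(\mathbf K)$. Dividing by $(nv)^2$ completes the proof. ∎

## Appendix B. Proof of Theorem 2

We have $\|\mathbf K_\lambda\|_{\rm op}\le\lambda$, so $N(\mathbf K_\lambda)\le\lambda\sqrt n$. Also $\mathbf K_\lambda\mathbf A=\mathbf A^2-\widehat{\mathbf A}_\lambda^2$ and $(\mathbf A^2)_{ii}=d_i$. Therefore $(\mathbf K_\lambda\mathbf P^\top)_{ii}=1-\nu_i$ and $b(\mathbf K_\lambda)=\nu(\lambda)$. Theorem 1 gives the first claim.

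Let $\sigma_k(\cdot)$ denote the $k$th singular value. If $\sigma_k(\mathbf A)\ge\lambda$, then Weyl's inequality gives $\sigma_k(\mathbf Q)\ge\sigma_k(\mathbf A)-\lambda/2\ge\sigma_k(\mathbf A)/2$. Hence $\|\widehat{\mathbf A}_\lambda\|_F^2\le4\|\mathbf Q\|_F^2$. The second claim follows from $\nu(\lambda)\le\|\widehat{\mathbf A}_\lambda\|_F^2/(nd_{\min})$. ∎

## Appendix C. Proof of Theorem 3

**Step 1. A good event.** Write $\Delta=n\rho_n$, $\mathbf E=\mathbf A-\mathbf Q$ and $m_i=\sum_j\mathbf Q_{ij}\le\Delta$. Given $\xi_i$, the variable $m_i/\rho_n$ is a sum of $n-1$ independent terms in $[0,1]$, each with mean at least $\kappa$. By the Chernoff bound and (2), $\min_im_i\ge\kappa\Delta/2$ with probability at least $1-n^{-2}$.

Now apply Proposition 2 conditionally on $\xi$, with $m=\max_im_i$. It gives $\|\mathbf E\|_{\rm op}\le7\sqrt m$ and $d_{\max}\ge m/2$, so $\lambda\ge14\sqrt m$. Hence, with probability at least $1-2n^{-2}$,
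$$\frac{\kappa\Delta}4\le d_i\le2\Delta\ \text{ for all }i,\qquad\|\mathbf E\|_{\rm op}\le7\sqrt\Delta\wedge\frac\lambda2 .\tag{4}$$

**Step 2. Conclusion.** On the event (4) we have $\Lambda\le8/\kappa$ and $\lambda^2\le800\Delta$. Since $\|\mathbf Q\|_F^2\le\Delta^2$, Theorem 2 gives $\nu(\lambda)\le16\rho_n/\kappa$. The risk is therefore at most $256\rho_n^2/\kappa^2+C\rho_n/(\kappa v)$. ∎

## Appendix D. Proofs of Lemma 1 and Theorem 4

### Proof of Lemma 1

**Step 1. Constructing hypotheses.** We may assume $\bar\theta>0$. Let $g$ be a standard Gaussian vector independent of $Z$. Set $\alpha=\mathbf Hg$ and $\phi(s)=\frac12\arctan s$, and define
$$f_i^\pm(w,x)=\phi\Big(\alpha_i\pm\frac{\theta_i}4(x-p)\Big).$$
The function $\phi$ and its first three derivatives are bounded by $1$, so $f^\pm\in\mathcal F_3$. Let $\mathbb P_\pm$ be the joint law of $(g,Z,Y)$ under $f^\pm$.

**Step 2. Bounding the divergence.** Since $(\mathbf PZ)_i-p=(\mathbf Pz)_i$, we have coordinatewise
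$$Y=\phi\big(\mathbf H(g\pm\tfrac14\mathbf Lz)\big).$$
Under both hypotheses, the data $(Z,Y)$ are the same function of the pair $(Z,\,g\pm\frac14\mathbf Lz)$. By data processing, the Kullback–Leibler divergence between the two laws of $(Z,Y)$ is at most $\frac18\mathbb E\|\mathbf Lz\|^2\le\frac18$. By Pinsker's inequality, their total variation distance is at most $1/4$. Thus every estimator satisfies
$$\mathbb P_+(\hat\tau\le0)+\mathbb P_-(\hat\tau>0)\ge\tfrac34 .\tag{5}$$

**Step 3. Separating the effects.** Under $f^+$, all $\tau_i$ are nonnegative. Since $\phi'\ge1/40$ on $[-17/4,17/4]$, we have $\tau_i\ge\theta_i/160$ whenever $|\alpha_i|\le4$. Chebyshev's inequality gives $\mathbb P(|\alpha_i|>4)\le1/16$. By Markov's inequality, with probability at least $7/8$ the units with $|\alpha_i|>4$ carry at most half of $\sum_i\theta_i$.

Hence $\mathbb P_+(\tau\ge t)\ge7/8$ for $t=\bar\theta/320$. In the same way, $\mathbb P_-(\tau\le-t)\ge7/8$. Combining these with (5) yields
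$$\mathbb P_+(|\hat\tau-\tau|\ge t)+\mathbb P_-(|\hat\tau-\tau|\ge t)\ge\tfrac12 .$$
One of the two Bayes risks is therefore at least $t^2/4$, and so is the maximal risk. ∎

### Proof of Theorem 4

We work on the event (4) and fix any design. Let all $\theta_i$ equal $\theta_0=\kappa\sqrt{\rho_n}/40$. Set
$$\mathbf H=\frac1{\sqrt2}\begin{pmatrix}\mathbf I&\dfrac{d_{\min}}{\rho_n\sqrt n}\mathbf D^{-1}\mathbf Q\end{pmatrix},\qquad \mathbf L=\sqrt2\,\theta_0\begin{pmatrix}\mathbf D^{-1}\mathbf E\\[2pt] \dfrac{\rho_n\sqrt n}{d_{\min}}\mathbf I\end{pmatrix}.$$
Then $\mathbf H\mathbf L=\theta_0\mathbf D^{-1}(\mathbf E+\mathbf Q)=\theta_0\mathbf P$. The rows of $\mathbf Q$ have norm at most $\rho_n\sqrt n$, so the rows of $\mathbf H$ have norm at most $1$. Every assignment satisfies $\|z\|^2\le n$, and hence
$$\|\mathbf Lz\|^2\le\frac{2\theta_0^2\,(49\Delta n+\Delta^2)}{d_{\min}^2}\le\frac{32\theta_0^2}{\kappa^2}\Big(\frac{49}{\rho_n}+1\Big)\le1 .$$
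Lemma 1 now gives the result. ∎

## Appendix E. Proof of Theorem 5

Constants in this proof may depend on $\kappa,p,\gamma,c_0$. By (2), $\Delta\to\infty$. On the event (4) we have $d_i\asymp\Delta$, $\lambda\asymp\sqrt\Delta$, $\Lambda=O(1)$, $\|\mathbf K\|_{\rm op}\le2\lambda$ and $\|\mathbf P\|_F^2=O(n/\Delta)$. The matrix $\mathbf K$ is symmetric with zero diagonal.

**Step 1. The surrogate is small in every row.** We show that $\max_j\nu_j\to0$ in probability. Let $\boldsymbol\Pi$ project onto the eigenvectors with $|\mu_k|\ge\lambda$. For any vector $w$,
$$\lambda\|\boldsymbol\Pi w\|\le\|\boldsymbol\Pi\mathbf Aw\|\le\|\mathbf Qw\|+\|\boldsymbol\Pi\mathbf Ew\| .$$
We iterate this inequality and use $\|\mathbf E\|_{\rm op}\le\lambda/2$. For every fixed $k_0$, this gives
$$\|\widehat{\mathbf A}_\lambda e_j\|=\|\boldsymbol\Pi\mathbf Ae_j\|\le\sum_{k=0}^{k_0}\lambda^{-k}\|\mathbf Q\mathbf E^ke_j\|+2^{-k_0}\|\mathbf E\|_{\rm op}.\tag{6}$$

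We bound the entries of $\mathbf Q\mathbf E^k$ by counting walks, as in Erdős et al. (2013). Condition on $\xi$, and expand $(\mathbf Q\mathbf E^k)_{lj}^{2h}$ as a sum over $2h$ walks of length $k$ that start at $j$. The entries of $\mathbf Q$ contribute a factor of at most $\rho_n^{2h}$.

A term has nonzero mean only if every edge in it is used at least twice. The walks then cover $q\le kh$ distinct edges. These form a connected graph containing $j$ and at most $q$ other nodes. There are at most $C_{k,h}n^q$ such terms, and in each the product of entries of $\mathbf E$ has mean at most $\rho_n^q$ in absolute value. Averaging over the edges, we obtain
$$\mathbb E\big[(\mathbf Q\mathbf E^k)_{lj}^{2h}\mid\xi\big]\le C_{k,h}\,\rho_n^{2h}\Delta^{kh}.$$

Take $h>4/\gamma$. By Markov's inequality and a union bound, with probability tending to one all entries of $\mathbf Q\mathbf E^k$ are at most $n^{\gamma/4}\rho_n\Delta^{k/2}$ in absolute value. On that event,
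$$\max_j\|\mathbf Q\mathbf E^ke_j\|\le n^{\gamma/4}\sqrt{\rho_n}\,\Delta^{(k+1)/2}\le n^{-\gamma/4}\Delta^{(k+1)/2}.$$
Thus (6) gives $\max_j\|\widehat{\mathbf A}_\lambda e_j\|\le(o_{\mathbb P}(1)+7\cdot2^{-k_0})\sqrt\Delta$. Since $k_0$ is arbitrary, the claim follows.

From now on we condition on the network and on $f$. We may assume that (4) holds, that $\max_j\nu_j=o(1)$, and that $s_n^2\ge c_0\rho_n$.

**Step 2. Removing the dependence on neighbors.** Let $Y_i^0=a_i+\delta_iz_i$, $U=Y-Y^0$ and $x=\mathbf Pz$. Then $|U_i|\le|x_i|$, so
$$\mathbb E\|\mathbf KU\|^2\le\|\mathbf K\|_{\rm op}^2\,v\|\mathbf P\|_F^2=O(n).\tag{7}$$

We claim that $\operatorname{Var}(U^\top\mathbf Kz)=O(n)$. Apply Proposition 1 and (3), with $U$ in place of $Y$ and $\mathbf J_{ij}=\partial_jU_i$. The first term of (3) is controlled by (7). For $i\ne j$ we have $|\mathbf J_{ij}|\le\mathbf P_{ij}$, and $\mathbf K_{jj}=0$. The third term therefore has squared norm at most
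$$\sum_j\|\mathbf Pe_j\|^2\|\mathbf Ke_j\|^2\le\|\mathbf P\|_F^2\|\mathbf K\|_{\rm op}^2=O(n).$$

For the second term, write $f_i'(Z_i,p)=\beta_i+\eta_iz_i$, where $|\beta_i|\le1$ and $|\eta_i|\le2$. Put $\epsilon_i=|x_i|+1/d_i$. Since $f\in\mathcal F_2$,
$$\mathbf J_{ij}=\mathbf P_{ij}\beta_i+\mathbf P_{ij}\eta_iz_i+\mathbf J'_{ij},\qquad|\mathbf J'_{ij}|\le\epsilon_i(2\mathbf I+\mathbf P)_{ij}.$$
We bound the expected squared norms of the three corresponding parts of $\mathbf J^\top\mathbf Kz$.

- The first equals $v\|\mathbf P^\top\operatorname{diag}(\beta)\mathbf K\|_F^2\le\|\mathbf P\|_F^2\|\mathbf K\|_{\rm op}^2=O(n)$.
- Coordinate $j$ of the second is the quadratic form $\sum_{i\ne l}\mathbf P_{ij}\eta_i\mathbf K_{il}z_iz_l$. Its second moment is at most $2v^2\sum_{i,l}\mathbf P_{ij}^2\eta_i^2\mathbf K_{il}^2$. The sum over $j$ is $O(\|\mathbf P\|_F^2\|\mathbf K\|_{\rm op}^2)=O(n)$.
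- The third is at most $9\Lambda\sum_i\mathbb E[\epsilon_i^2(\mathbf Kz)_i^2]$. For any vector $w$ we have $\mathbb E(w^\top z)^4\le3\|w\|^4$. Hence $\mathbb E\epsilon_i^4=O(\Delta^{-2})$ and $\mathbb E(\mathbf Kz)_i^4=O(\Delta^2)$. By the Cauchy–Schwarz inequality, the sum is $O(n)$.

This proves the claim. The bias is at most $\nu(\lambda)=O(\rho_n)$, and $n^{-1/2}=o(\sqrt{\rho_n})$. Therefore
$$\hat\tau_\lambda-\tau=\frac{F^0}{nv}+o_{\mathbb P}(\sqrt{\rho_n}),\qquad F^0=a^\top\mathbf Kz+\sum_{i<j}(\delta_i+\delta_j)\mathbf K_{ij}z_iz_j .$$

**Step 3. Normality.** The polynomial $F^0$ has mean zero and variance $(nv)^2s_n^2\ge c_0v^2n\Delta$. The influence of $z_j$, in the sense of Proposition 3, is at most $(\mathbf Ka)_j^2+O(\Delta)$. Since $|a_i|\le1$, Step 1 gives
$$|(\mathbf Ka)_j|\le d_j+\sqrt n\,\|\widehat{\mathbf A}_\lambda e_j\|=o(\sqrt{n\Delta})$$
uniformly in $j$. By Proposition 3, we may replace $z/\sqrt v$ by a standard Gaussian vector $g$.

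After normalization, $F^0$ becomes $w^\top g+g^\top\mathbf Sg$. Here $\mathbf S$ is symmetric with trace zero, $\|w\|^2+2\|\mathbf S\|_F^2=1$, and $\|\mathbf S\|_{\rm op}=O(n^{-1/2})$. Work in an eigenbasis of $\mathbf S$, with eigenvalues $\omega_k$. The logarithm of the characteristic function is
$$\sum_k\Big[-\mathrm it\omega_k-\tfrac12\log(1-2\mathrm it\omega_k)-\frac{t^2w_k^2}{2(1-2\mathrm it\omega_k)}\Big]=-\frac{t^2}2+o(1).$$
This proves asymptotic normality.

**Step 4. The variance estimator.** We have $\mathbb E\|\mathbf KY^0\|^2=\|\mathbf Ka\|^2+v\sum_i\delta_i^2\|\mathbf Ke_i\|^2$. Using $(\delta_i+\delta_j)^2\le2\delta_i^2+2\delta_j^2$, we get
$$s_n^2\le\frac{2\,\mathbb E\|\mathbf KY^0\|^2}{n^2v}.$$
Next, $\partial_j\|\mathbf KY^0\|^2=2\delta_j(\mathbf K^2Y^0)_j+(1-2Z_j)\delta_j^2\|\mathbf Ke_j\|^2$. Proposition 1 thus gives $\operatorname{Var}\|\mathbf KY^0\|^2=O(n\Delta^2)$. Together with (7) and $\|\mathbf KY^0\|=O(\sqrt{n\Delta})$, this yields
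$$\|\mathbf KY\|^2=\mathbb E\|\mathbf KY^0\|^2+o_{\mathbb P}(n\Delta).$$
Hence $\hat s_n^2\ge s_n^2-o_{\mathbb P}(\rho_n)$. Finally, $\|\mathbf KY\|^2\le4\lambda^2n$ gives $\hat s_n^2=O(\rho_n)$. ∎

## Appendix F. Proof of Theorem 6

The upper bound follows from Theorem 1 applied to a minimizer $\mathbf K$.

For the lower bound, let $\mathcal M$ be the convex hull of the matrices $yu^\top$ with $y\in[-1,1]^n$ and $\|u\|\le1$. This set is compact, and $N(\mathbf K)=\max_{\mathbf M\in\mathcal M}\langle\mathbf K,\mathbf M\rangle$ for the trace inner product. Therefore
$$b(\mathbf K)+\frac{N(\mathbf K)}n=\max_{\theta\in[-1,1]^n,\ \mathbf M\in\mathcal M}\Big\{\bar\theta+\frac1n\big\langle\mathbf K,\mathbf M-\operatorname{diag}(\theta)\mathbf P\big\rangle\Big\}.$$
The expression in braces is affine in $\mathbf K$ and in $(\theta,\mathbf M)$, and the maximum is over a compact convex set. The minimax theorem gives
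$$r(\mathbf A)=\max\big\{\bar\theta:\ \theta\in[-1,1]^n,\ \operatorname{diag}(\theta)\mathbf P\in\mathcal M\big\}.$$

The set $\mathcal M$ is closed under setting rows to zero. We may thus replace $\theta$ by its positive part, so there is a maximizer $\theta\in[0,1]^n$. Write $\operatorname{diag}(\theta)\mathbf P=\sum_kw_ky_ku_k^\top$ as a convex combination. Let $\mathbf H$ have columns $\sqrt{w_k}\,y_k$, and let $\mathbf L$ have rows $\sqrt{w_k}\,u_k^\top$. The rows of $\mathbf H$ have norm at most $1$. Under the Bernoulli design, $\mathbb E\|\mathbf Lz\|^2=v\|\mathbf L\|_F^2\le1$. Lemma 1 gives $R(\mathbf A,\mathcal F_3)\ge c\,r(\mathbf A)^2$. ∎

## Appendix G. Proofs of Corollaries 1 and 2

### Proof of Corollary 1

Let $|\mathbf A|=\sum_k|\mu_k|u_ku_k^\top$ and $\mathbf S=\sum_k\operatorname{sign}(\mu_k)u_ku_k^\top$. The matrix $|\mathbf A|$ commutes with all automorphisms of the network, so each of its diagonal entries equals $\bar e=\mathcal E/n$. Also $\Lambda=1$.

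The matrix $\mathbf K=(d/\bar e)\mathbf S$ has $b(\mathbf K)=0$ and $N(\mathbf K)/n\le d\sqrt n/\mathcal E$. The matrix $\mathbf K=0$ shows that $r(\mathbf A)\le1$. Theorem 6 then gives the upper bound.

For the lower bound, let all $\theta_i$ equal $\theta_0=1\wedge d\sqrt n/\mathcal E$. Set
$$\mathbf H=|\mathbf A|^{1/2}/\sqrt{\bar e},\qquad\mathbf L=\theta_0\sqrt{\bar e}\,|\mathbf A|^{1/2}\mathbf S/d .$$
Then $\mathbf H\mathbf L=\theta_0\mathbf P$, the rows of $\mathbf H$ have unit norm, and $\|\mathbf L\|_F^2=\theta_0^2\mathcal E^2/(nd^2)\le1$. Lemma 1 applies. ∎

For disjoint cliques, $\mathcal E=2dn/(d+1)$. For the ring, the eigenvalues are the values at $2\pi j/n$ of the Dirichlet kernel of order $d/2$, minus one. The $L^1$ norm of this trigonometric polynomial is of order $\log d$. For $n\ge3d$, the Marcinkiewicz–Zygmund inequalities give $\mathcal E\asymp n\log d$ (Zygmund, 2002, Chapters II and X).

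### Proof of Corollary 2

On the event of Proposition 2, we have $\kappa d/2\le d_i\le2d$, $\Lambda\le4/\kappa$ and $\|\mathbf A-\mathbf Q\|_{\rm op}\le7\sqrt d$. The numbers
$$t_i=\big((\mathbf A-\mathbf Q)\mathbf P^\top\big)_{ii}=\sum_j\mathbf P_{ij}(1-\mathbf Q_{ij})$$
lie in $[1/2,1]$. Hence $\mathbf K=\operatorname{diag}(1/t_i)(\mathbf A-\mathbf Q)$ has $b(\mathbf K)=0$ and $N(\mathbf K)\le14\sqrt{nd}$. Thus $r(\mathbf A)\le14\sqrt{d/n}$, and Theorem 6 gives the upper bound. The estimator in that theorem depends only on $\mathbf A$, so $\mathbf Q$ need not be known.

For the lower bound, let all $\theta_i$ equal $\theta_0=\sqrt{\kappa d/n}\le1$, and take $\mathbf H=\mathbf I$ and $\mathbf L=\theta_0\mathbf P$. Then $\mathbb E\|\mathbf Lz\|^2=v\theta_0^2\sum_i1/d_i\le1$, and Lemma 1 applies. ∎

## Appendix H. Tools

**Proposition 1** (Efron–Stein inequality; Boucheron et al., 2013, Theorem 3.1). *Under the Bernoulli design, every function $F$ of $Z$ satisfies $\operatorname{Var}F\le v\sum_j\mathbb E(\partial_jF)^2$.*

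**Proposition 2.** *Let the edges of a graph on $n\ge2$ nodes appear independently with probabilities $\mathbf Q_{ij}$. Put $m_i=\sum_j\mathbf Q_{ij}$ and $m=\max_im_i$. If $\min_im_i\ge C\log n$, then with probability at least $1-n^{-2}$,*
$$m_i/2\le d_i\le2m_i\ \text{ for all }i,\qquad\|\mathbf A-\mathbf Q\|_{\rm op}\le7\sqrt m .$$

*Proof.* The bounds on the degrees follow from the Chernoff bound and a union bound. Corollary 3.12 and Remark 3.13 of Bandeira and van Handel (2016) give, for an absolute constant $C'$,
$$\mathbb P\big(\|\mathbf A-\mathbf Q\|_{\rm op}\ge6\sqrt m+t\big)\le2n\,e^{-t^2/C'}.$$
Take $t=\sqrt m$. ∎

**Proposition 3** (Invariance principle; Mossel et al., 2010, Theorem 2.1). *Let $X_1,\dots,X_n$ be independent with mean zero, variance one and $\mathbb E|X_j|^3\le B$. Let $F(x)=\sum_{S\ne\emptyset}c_S\prod_{j\in S}x_j$ have degree at most two and satisfy $\sum_Sc_S^2=1$. Call $\sum_{S\ni j}c_S^2$ the influence of coordinate $j$, and suppose that all influences are at most $\iota$. Then, for a standard Gaussian vector $g$,*
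$$\sup_t\big|\mathbb P(F(X)\le t)-\mathbb P(F(g)\le t)\big|\le C\,B^{1/3}\iota^{1/16}.$$
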